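\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb}
\usepackage[margin=1.25in]{geometry}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{question}[theorem]{Question}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\SU}{\mathrm{SU}}
\newcommand{\SL}{\mathrm{SL}}
\newcommand{\PSL}{\mathrm{PSL}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\diag}{\operatorname{diag}}

\title{Counting $\SL(2,\C)$-abelian surgeries}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
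Baldwin and Sivek proved that torus knots are the only knots in $S^3$ with infinitely many $\SL(2,\C)$-abelian Dehn surgeries. We prove the sharp form of their theorem. Any other knot has at most four nontrivial $\SL(2,\C)$-abelian surgeries, at most one of the slopes is not an integer, and such a slope is a half-integer. The $(-2,3,7)$ pretzel knot attains all of these bounds. We also prove that the ordinary A-polynomial distinguishes torus knots from all other fibered knots, and that a fibered knot whose A-polynomial is a product of binomials is a graph knot.
\end{abstract}

\maketitle

\section{Introduction}\label{sec:intro}

Given a group $G$, a 3-manifold is said to be \emph{$G$-abelian} if its fundamental group has no homomorphism to $G$ with nonabelian image. Lens spaces are $G$-abelian for every $G$. For $G=\SU(2)$ or $\SL(2,\C)$ there are also toroidal examples, the first of which were found by Motegi \cite{motegi}. It is natural to ask how much of the cyclic surgery theorem \cite{cgls} survives when lens spaces are replaced by these larger classes. For a knot $K\subset S^3$, let
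\[ \cA(K)=\{\, r\in\Q \mid S^3_r(K) \text{ is $\SL(2,\C)$-abelian}\,\}. \]

Sivek and Zentner \cite{sz-pillowcase} conjectured that only torus knots have infinitely many $\SU(2)$-abelian surgeries. Baldwin and Sivek \cite[Theorem~1.1]{bs-torus} proved the $\SL(2,\C)$ version of this conjecture: $\cA(K)$ is finite unless $K$ is a torus knot. Their argument for satellite knots uses the limit of an infinite sequence of abelian slopes, so it gives no bound on the size of $\cA(K)$ and does not restrict any individual slope. Our main result gives optimal bounds on both the number of slopes and their denominators.

\begin{theorem}\label{thm:main}
If $K\subset S^3$ is not a torus knot, then:
\begin{itemize}
\item $\cA(K)$ has at most four elements;
\item every element of $\cA(K)$ lies in $\frac12\Z$, and at most one is not an integer.
\end{itemize}
\end{theorem}

None of these bounds can be improved:

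\begin{theorem}\label{thm:pretzel}
The pretzel knot $P(-2,3,7)$ has $\cA(P(-2,3,7))=\{18,\frac{37}{2},19,20\}$.
\end{theorem}

The first three of these slopes were already known to be $\SU(2)$-abelian. Sivek and Zentner \cite[\S1 and Example~7.4]{sz-menagerie} gave this knot as an example with three nontrivial $\SU(2)$-abelian surgeries, and left open whether a non-torus knot can have more. The slope $20$ shows that it can.

Since $ab+\frac1m\in\cA(T_{a,b})$ for all integers $m\neq0$, Theorem~\ref{thm:main} shows that a single surgery can be enough to recognize a torus knot.

\begin{corollary}
The following are equivalent for a knot $K\subset S^3$:
\begin{itemize}
\item $K$ is a torus knot;
\item $\cA(K)$ contains five slopes;
\item $\cA(K)$ contains two non-integral slopes;
\item $\cA(K)$ contains a slope with denominator at least $3$.
\end{itemize}
\end{corollary}

Our second subject is the A-polynomial $A_K(M,L)$ of Cooper, Culler, Gillet, Long, and Shalen \cite{ccgls}. Baldwin and Sivek \cite[Theorem~1.2]{bs-torus} proved that the \emph{enhanced} A-polynomial, which ignores the abelian representations, has Newton polygon contained in a line only for torus knots. They asked whether $A_K$ itself distinguishes torus knots from all others \cite[Question~1.5]{bs-torus}. The difficulty is that irreducible representations might contribute a second copy of the factor $L-1$, which $A_K$ would not record.

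We say that $A_K$ is a \emph{product of binomials} if each of its irreducible factors over $\C$ is, up to a monomial, of the form $M^aL^b-\zeta$ with $\zeta\in\C^*$. The \emph{slope} of such a factor is $a/b$. A \emph{graph knot} is a knot whose exterior has no hyperbolic JSJ piece.

\begin{theorem}\label{thm:apoly}
Let $K\subset S^3$ be a fibered knot, or more generally a knot all of whose companions of winding number zero are graph knots.
\begin{itemize}
\item If $A_K$ is a product of binomials, then $K$ is a graph knot.
\item If in addition these binomials have at most one nonzero slope, then $K$ is a torus knot.
\end{itemize}
\end{theorem}

The A-polynomial of a nontrivial torus knot $T_{a,b}$ is a product of binomials of slopes $0$ and $ab$, so we obtain:

\begin{corollary}
A fibered knot with the same A-polynomial as a torus knot is a torus knot.
\end{corollary}

The knots satisfying the hypothesis of \cite[Theorem~1.2]{bs-torus} are fibered, as explained in \cite[\S1.1]{bs-torus}, so Theorem~\ref{thm:apoly} contains that result. Schilder \cite{schilder} showed that A-polynomials of graph knots are products of binomials, conjectured the converse, and checked it for some families of satellites. The first part of Theorem~\ref{thm:apoly} proves his conjecture for all knots satisfying our hypothesis.

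Two problems remain open here. We do not prove the $\SU(2)$ conjecture of Sivek and Zentner, because we use holonomy representations to rule out hyperbolic surgeries. We also do not answer \cite[Question~1.5]{bs-torus} in full. By Theorem~\ref{thm:apoly}, what is left of it is the following.

\begin{question}
Can a knot with a non-graph companion of winding number zero have the A-polynomial of a torus knot?
\end{question}

\subsection{Proof sketch}
One $\SL(2,\C)$-abelian surgery already makes $K$ or its mirror an instanton L-space knot, and hence fibered. If $K$ is hyperbolic, then every abelian surgery is a lens space or is toroidal. The theory of exceptional surgeries then shows that a knot with five abelian slopes has exactly three toroidal surgeries, all abelian, and belongs to an explicit list. For each knot on the list we find a toroidal surgery that is not abelian.

For a satellite $K=P(C)$ we induct on the genus. Two lemmas from \cite{bs-torus} reduce us to the case where $P(U)$ and $C=T_{c,d}$ are both torus knots. We then fill the pattern exterior along the cabling slope $cd$ of $C$, obtaining a knot $K'$ which inherits the non-integral abelian slopes of $K$. The slopes $0$ and $cd$ are too far apart to both be exceptional on a hyperbolic manifold with two or more cusps. This forces $K'$ not to be a torus knot, and the induction applies. The same filling argument proves Theorem~\ref{thm:apoly}. Twisted patterns of this kind also appear in the A-polynomial computations of \cite{schilder}.

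\subsection{Organization}
In \S\ref{sec:prelim} we collect background and prove some basic facts about abelian slopes. In \S\ref{sec:pretzel} we study $P(-2,3,7)$. We prove Theorem~\ref{thm:main} for hyperbolic knots in \S\ref{sec:hyperbolic}, and complete the proofs of Theorems~\ref{thm:main} and~\ref{thm:pretzel} in \S\ref{sec:satellites}. We prove Theorem~\ref{thm:apoly} in \S\ref{sec:apoly}.

\section{Preliminaries}\label{sec:prelim}

We regard the unknot $U$ as a torus knot. We write $E_K$ for the exterior of $K$, and $\mu_K,\lambda_K$ for its meridian and longitude. The distance between slopes is $\Delta(\cdot,\cdot)$, and $X(\alpha)$ is the filling of $X$ along $\alpha$. Since $\mu_K$ normally generates the knot group, a nonabelian representation never sends it to $\pm1$.

We call a subset of $\Q$ \emph{sparse} if it satisfies the conclusions of Theorem~\ref{thm:main}: it lies in $\frac12\Z$, has at most four elements, and contains at most one non-integer. Subsets, integer translates and integer multiples of sparse sets are sparse.

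\subsection{Instanton L-space knots}
An \emph{instanton L-space} is a rational homology sphere $Y$ whose framed instanton homology has rank $|H_1(Y)|$. An \emph{instanton L-space knot} is a knot with a positive surgery of this kind.

\begin{proposition}\label{prop:lspace}
Let $K$ be a nontrivial knot and $r\in\cA(K)$. Then $r\neq0$. If $r>0$, then $K$ is an instanton L-space knot, $K$ is fibered and strongly quasipositive, and $r\geq 2g(K)-1$. If $r<0$, the same holds for the mirror of $K$ and the slope $-r$.
\end{proposition}

\begin{proof}
Kronheimer and Mrowka \cite{km} proved that surgeries with $|r|\leq2$ are never $\SU(2)$-abelian, so after mirroring we may take $r=p/q>0$.

Suppose that $\Delta_K(\zeta^2)=0$ for some $p$th root of unity $\zeta$. By a theorem of Burde and de Rham (see \cite[\S6]{ccgls}), there is a nonabelian upper triangular representation $\rho$ of $\pi_1(E_K)$ with $\rho(\mu_K)=\diag(\zeta,\zeta^{-1})$. The longitude lies in the second commutator subgroup, so $\rho(\lambda_K)=1$. Thus $\rho$ descends to $\pi_1(S^3_r(K))$, which is a contradiction.

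It follows that $\Delta_K(\zeta^2)\neq0$ for every $p$th root of unity $\zeta$. Under this condition, an $\SU(2)$-abelian $p/q$-surgery is an instanton L-space \cite[\S4]{bs-stein}. The other claims are then \cite[Theorem~1.15]{bs-lspace}.
\end{proof}

\subsection{Seifert fibered spaces and torus knots}
Sivek and Zentner classified the $\SU(2)$-abelian Seifert fibered spaces \cite[Theorem~1.2]{sz-menagerie}. We need only the following case.

\begin{theorem}\label{thm:seifert}
An $\SU(2)$-abelian Seifert fibered space with finite cyclic first homology is $S^3$ or a lens space.
\end{theorem}

Together with Moser's description of surgeries on torus knots \cite{moser}, this shows that a nontrivial torus knot satisfies
\begin{equation}\label{eq:torus}
\cA(T_{a,b})\subset\{ab\}\cup\{ab+\tfrac1m \mid m\in\Z\setminus\{0\}\}.
\end{equation}
The slopes $ab+\frac1m$ give lens spaces. We will also use a standard family of representations.

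\begin{lemma}\label{lem:torus-reps}
Let $C=T_{c,d}$ be a nontrivial torus knot and let $h=\mu_C^{cd}\lambda_C$. For every $g\in\SL(2,\C)$ other than $\pm1$, there is a nonabelian representation $\rho\colon\pi_1(E_C)\to\SL(2,\C)$ with $\rho(\mu_C)=g$ and $\rho(h)=-1$.
\end{lemma}

\begin{proof}
We have $\pi_1(E_C)=\langle x,y\mid x^c=y^d\rangle$, with $h=x^c$ and $\mu_C=x^jy^k$ where $dj+ck=1$. For $s\in\C$, let
\[ \rho(x)=\begin{pmatrix} e^{\pi i/c}&1\\0&e^{-\pi i/c}\end{pmatrix},\qquad
\rho(y)=\begin{pmatrix} e^{\pi i/d}&0\\ s&e^{-\pi i/d}\end{pmatrix}. \]
These matrices do not commute, and $\rho(x)^c=\rho(y)^d=-1$. Since $c\nmid j$ and $d\nmid k$, the trace of $\rho(x^jy^k)$ is a nonconstant affine function of $s$, so we can make it equal to $\tr g$. Non-central matrices with equal traces are conjugate in $\SL(2,\C)$, so a conjugate of $\rho$ has the required properties.
\end{proof}

\subsection{Satellite knots}
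Let $K=P(C)$ be a satellite with winding number $w\geq0$, and write $E_K=V\cup E_C$, where $V$ is the exterior of the pattern $P$ in the solid torus. Then $H_1(V)$ is freely generated by $\mu_K$ and $\lambda_C$, and
\begin{equation}\label{eq:homology}
\mu_C=w\mu_K,\qquad \lambda_K=w\lambda_C \qquad\text{in } H_1(V).
\end{equation}
If $K$ is fibered then $w\neq0$ \cite[Corollary~4.15]{bz}. The following facts are Lemmas 2.4, 5.3 and 5.4 and Corollary 2.3 of \cite{bs-torus}, combined with Proposition~\ref{prop:lspace}.

\begin{proposition}\label{prop:bs}
If $K=P(C)$ is a satellite knot with $\cA(K)\neq\emptyset$, then:
\begin{itemize}
\item $w\geq1$ and $P(U)$ is nontrivial;
\item $\cA(K)\subset\cA(P(U))$ and $\cA(K)\subset w^2\cdot\cA(C)$;
\item $\pm\Delta_K(t)=t^{g}-t^{g-1}+(\text{lower order terms})$, where $g=g(K)$.
\end{itemize}
\end{proposition}

Every JSJ piece of a nontrivial knot exterior is hyperbolic, a torus knot exterior, a cable space, or a composing space. To fill the hyperbolic pieces we use the following consequence of \cite[Theorem~1.1 and Corollary~1.4]{gw}.

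\begin{theorem}\label{thm:distance}
Let $N$ be a compact orientable hyperbolic 3-manifold whose boundary consists of at least two tori. If $\alpha,\beta$ are slopes on one of these tori and $\Delta(\alpha,\beta)\geq6$, then $N(\alpha)$ or $N(\beta)$ is hyperbolic.
\end{theorem}

\section{The $(-2,3,7)$ pretzel knot}\label{sec:pretzel}

The character variety of $P(-2,3,7)$ is well known, going back to \cite{ccgls}. Our result depends on a sign, namely on whether $\mu^{20}\lambda$ is sent to $1$ or to $-1$, so we give the computation in full.

\begin{proposition}\label{prop:pretzel}
The set $\cA(P(-2,3,7))$ contains $18$, $\frac{37}{2}$, $19$ and $20$, and does not contain $16$.
\end{proposition}

\begin{proof}
By \cite[Proposition~2.1]{nakae}, the knot group is
\[ \langle c,l\mid clc\,l^2\,clc=lcl^3cl\rangle,\qquad \mu=c,\qquad \mu^{19}\lambda=lcl^3cl^3cl. \]
In terms of the generators $x=l^{-1}$ and $y=lcl$, we have $\mu=xyx$, and the relation becomes
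\begin{equation}\label{eq:relation}
\mu y^2\mu=yx^{-1}y.
\end{equation}
Moreover $\mu^{19}\lambda=yx^{-1}yx^{-1}y$, and so \eqref{eq:relation} gives $\mu^{18}\lambda=y^2\mu x^{-1}y=y^2xy^2$.

Now let $x,y\in\SL(2,\C)$ be matrices that do not commute, so that $1,x,y$ are linearly independent. Let $X,Y,Z$ be the traces of $x,y,xy$. We use the identities
\[ a^{-1}=\tr(a)-a,\qquad gag=\tr(ga)\,g-a^{-1}, \]
valid for all $a,g\in\SL(2,\C)$. They give
\begin{align*}
\mu&=Zx+y-Y,\\
yx^{-1}y&=(XY-Z)y-x,\\
\mu y^2\mu&=T\mu+Yy-(Y^2-1),
\end{align*}
where $T=\tr(\mu y^2)=Z(YZ-X)-Y$. Comparing coefficients of $x$, $y$ and $1$, we see that \eqref{eq:relation} is equivalent to
\[ TZ=-1,\qquad T+Y=XY-Z,\qquad TY+Y^2=1. \]
Put $t=Y^2$. These equations imply that $t\neq0,1$, that $T=(1-t)/Y$, and that
\begin{equation}\label{eq:traces}
Z=\frac{Y}{t-1},\qquad X=\frac{2t-1}{t(t-1)}.
\end{equation}
Conversely, if \eqref{eq:traces} holds then $Z(YZ-X)-Y=(1-t)/Y$, and all three equations are satisfied.

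Consider such a representation. Each $\mu^j\lambda$ commutes with the non-central matrix $\mu$, so it is a linear combination of $\mu$ and $1$. By the Cayley--Hamilton theorem, we can write
\[ \mu^j\lambda=\alpha_j\mu-\alpha_{j-1},\qquad\text{where}\quad \alpha_{j+1}+\alpha_{j-1}=\tr(\mu)\,\alpha_j. \]
Taking determinants gives $\alpha_{j-1}\alpha_{j+1}=\alpha_j^2-1$. The coefficient of $x$ in $\mu^j\lambda$ is $Z\alpha_j$, and we have
\begin{align*}
\mu^{18}\lambda&=\tr(xy^2)\,y^2-x^{-1},\\
\mu^{19}\lambda&=(XY-Z)\,yx^{-1}y-y.
\end{align*}
The coefficients of $x$ here are $1$ and $-(XY-Z)=-1/Y$. Therefore
\[ \alpha_{18}=\frac{t-1}{Y},\qquad \alpha_{19}=\frac{1-t}{t},\qquad \alpha_{17}=\frac{\alpha_{18}^2-1}{\alpha_{19}}=\frac{t^2-3t+1}{1-t}. \]

Since $\alpha_{18}$ and $\alpha_{19}$ are nonzero, neither $\mu^{18}\lambda$ nor $\mu^{19}\lambda$ equals $1$. If $\mu^{20}\lambda=1$ then $\alpha_{19}=-1$, which says that $1-t=-t$. If $\mu^{37}\lambda^2=1$ then $\mu^{19}\lambda=(\mu^{18}\lambda)^{-1}$, so $\alpha_{19}=-\alpha_{18}$, which says that $Y=1$. Both are impossible. Thus the four listed slopes are abelian.

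Finally, choose $x,y$ with $(X,Y,Z)=(\frac32,\sqrt2,\sqrt2)$. Their commutator has trace $\frac54$, so they do not commute, and \eqref{eq:traces} holds with $t=2$. Then $\alpha_{17}=1$, so $\alpha_{16}=0$ and $\alpha_{15}=-1$. Hence $\mu^{16}\lambda=1$, and the slope $16$ is not abelian.
\end{proof}

\section{Hyperbolic knots}\label{sec:hyperbolic}

The goal of this section is the following case of Theorem~\ref{thm:main}.

\begin{theorem}\label{thm:hyperbolic}
If $K\subset S^3$ is hyperbolic, then $\cA(K)$ is sparse.
\end{theorem}

\begin{lemma}\label{lem:types}
If $K$ is hyperbolic and $r\in\cA(K)$, then $S^3_r(K)$ is a lens space or is toroidal.
\end{lemma}

\begin{proof}
Let $Y=S^3_r(K)$. Its first homology is finite cyclic, since $r\neq0$. It is not hyperbolic, because the holonomy would lift to $\SL(2,\C)$ \cite[Proposition~3.1.1]{cs}. By geometrization and Theorem~\ref{thm:seifert}, it suffices to show that $Y$ is irreducible.

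If $Y$ is reducible, then $r$ is an integer \cite{gl-reducible} and $|r|\leq2g(K)-1$ \cite{ms}. So $|r|=2g(K)-1$ by Proposition~\ref{prop:lspace}, and in particular $r$ is odd. Write $Y=Y_1\#Y_2$, where neither summand is $S^3$. Each $\pi_1(Y_i)$ has a non-central representation in $\SL(2,\C)$. This is clear if $H_1(Y_i)\neq0$, as this group has odd order, and otherwise it is a theorem of Zentner \cite{zentner}. After conjugating one of the two representations, their images do not commute. This gives a nonabelian representation of $\pi_1(Y_1)*\pi_1(Y_2)$, a contradiction.
\end{proof}

\subsection{Exceptional surgeries}
We now list the results that we need about lens space and toroidal surgeries.

\begin{theorem}\label{thm:exceptional}
Let $K\subset S^3$ be a hyperbolic knot.
\begin{enumerate}
\item $K$ has at most two lens space surgeries, and their slopes are integers \cite{cgls}.
\item $K$ has at most one non-integral toroidal slope \cite{gwz}. If there is one, then it is a half-integer and $K$ is an Eudave-Mu\~noz knot \cite{gl-toroidal}.
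\item $K$ has at most three toroidal slopes, unless its toroidal slopes are four consecutive integers \cite[Corollary~24.5]{gw}.
\item If $K$ has two nonzero toroidal slopes at distance exactly $4$, then $E_K$ is a filling of the exterior of the two-bridge link of type $3/10$ \cite[Theorem~24.4]{gw}.
\item If $K$ is fibered and strongly quasipositive, then there is an integer $\delta$ such that $S^3_r(K)$ has infinite fundamental group when $\Delta(r,\delta)\geq2$, and is hyperbolic when $\Delta(r,\delta)\geq3$.
\end{enumerate}
\end{theorem}

In (5), the knot supports the tight contact structure \cite{hedden}, so its monodromy is right-veering \cite{hkm}, and $\delta$ is the degeneracy slope of the suspended stable lamination. The statement combines theorems of Gabai, Gabai--Oertel and Wu, which are collected in \cite[\S2.1]{ni}.

Let $M_5$ be the exterior of the minimally twisted five-chain link. Let $M_3$ be the magic manifold, with the slope conventions of Martelli and Petronio \cite{mp}; it is a filling of $M_5$ \cite{mpr}. The link exterior in (4) is $M_3(-\frac12)$ \cite{mp}. The exteriors of the Eudave-Mu\~noz knots are also fillings of $M_5$: they are branched double covers of fillings of the pentangle \cite{gl-toroidal}, whose branched double cover is $M_5$ \cite{bdh,mpr}.

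Baker, Doleshal and Hoffman \cite{bdh} classified the hyperbolic fillings of $M_5$ with three lens space fillings. We use the version for knots in $S^3$ due to Audoux, Lecuona and Roukema \cite{alr}. The closed fillings in the statement below are tabulated in \cite{mp,alr}. We write $D^2(a,b)$ for a Seifert fibered space over the disk with two singular fibers, of orders $a$ and $b$.

\begin{theorem}\label{thm:chain}
Let $K\subset S^3$ be a hyperbolic knot with two lens space surgeries, and suppose that $E_K$ is a filling of $M_5$. Then $E_K$ is homeomorphic to one of
\[ A=M_3\big(-\tfrac32,-\tfrac{14}5\big),\qquad A_n=M_3\big(-\tfrac52,\tfrac{1-2n}{5n-2}\big)\quad(n\in\Z). \]
The manifold $A_0$ is the exterior of $P(-2,3,7)$. Each of the fillings $Y=A(-\frac52)$ and $Y=A_n(-3)$, $n\neq0$, is a union $D^2(2,3)\cup D^2(2,k)$ in which the two regular fibers meet once, where respectively
\[ \big(k,|H_1(Y)|\big)=(4,34)\qquad\text{and}\qquad\big(k,|H_1(Y)|\big)=\big(|3n-1|,\,|49n-17|\big). \]
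\end{theorem}

\subsection{Graph manifolds}
The next lemma shows that these fillings are not abelian. Similar arguments appear in \cite{motegi,sz-surgery}, and Bascap\`e \cite{bascape} has classified the $\SU(2)$-abelian unions of two such Seifert pieces. We prove just the estimate that we need.

\begin{lemma}\label{lem:graph}
Let $Y=X_1\cup_T X_2$, where $X_1=D^2(2,3)$ and $X_2=D^2(2,k)$ with $k\geq2$, and suppose that the regular fibers $h_1,h_2\subset T$ meet once. If $Y$ is $\SL(2,\C)$-abelian and $H_1(Y)$ is finite cyclic, then
\[ \big|\,|H_1(Y)|-12k\,\big|\leq4. \]
\end{lemma}

\begin{proof}
The curve $h_1$ is a section of the fibration of $\partial X_2$, so we can write
\[ H_1(X_2)=\langle u,v,h_2\mid 2u=\beta h_2,\ kv=\beta'h_2\rangle,\qquad h_1=u+v, \]
where $\beta$ is odd and $\gcd(\beta',k)=1$. Let $e=k\beta+2\beta'$ and $f=\gcd(2k,e)$. The rational longitude of $X_2$ is
\[ \lambda_2=(2k\,h_1-e\,h_2)/f. \]
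Since $\gcd(k,e)=\gcd(k,2\beta')$ divides $2$, we see that $f$ divides $4$. In the same way, the longitude of $X_1$ is $\lambda_1=6h_2-e'h_1$ for some $e'$ coprime to $6$.

Now $X_1$ is a trefoil exterior. Pinching it to a solid torus gives a map $Y\to X_2(\lambda_1)$ which is surjective on $\pi_1$ and an isomorphism on $H_1$. So $X_2(\lambda_1)$ is $\SL(2,\C)$-abelian, with finite cyclic first homology. It is Seifert fibered over $S^2(2,k,|e'|)$, and hence $|e'|=1$ by Theorem~\ref{thm:seifert}. The presentation above gives
\[ |H_1(Y)|=|H_1(X_2(\lambda_1))|=|12k-ee'|, \]
so it remains to prove that $|e|\leq4$.

Suppose that $|e|>4$. Then $\Delta(\lambda_2,h_1)=|e|/f\geq2$, so $X_1(\lambda_2)$ is Seifert fibered over $S^2$ with three singular fibers. Its first homology is finite cyclic because $\lambda_2\neq\lambda_1$. By Theorem~\ref{thm:seifert}, there is a nonabelian representation $\rho\colon\pi_1(X_1)\to\SU(2)$ with $\rho(\lambda_2)=1$.

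The restriction of $\rho$ to $T$ takes values in a circle subgroup, and it factors through the image of $H_1(T)$ in $H_1(X_2)/\text{torsion}\cong\Z$. The circle is a divisible group, so this restriction extends to an abelian representation of $\pi_1(X_2)$. Thus $\rho$ extends over $Y$, a contradiction.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:hyperbolic}]
By Lemma~\ref{lem:types} and parts (1) and (2) of Theorem~\ref{thm:exceptional}, the set $\cA(K)$ lies in $\frac12\Z$ and contains at most one non-integer. Suppose for a contradiction that $|\cA(K)|\geq5$. By Proposition~\ref{prop:lspace}, we may assume after mirroring that $K$ is fibered and strongly quasipositive.

We claim that $K$ has at most three toroidal slopes and that $E_K$ is a filling of $M_5$. If $\cA(K)$ contains a non-integer, then that slope is toroidal, and the claim follows from (2) and (3). Otherwise $\cA(K)\subset\Z$, and then (5) forces
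\[ \cA(K)=\{\delta-2,\delta-1,\delta,\delta+1,\delta+2\}. \]
The surgeries of slopes $\delta\pm2$ have infinite fundamental group, so they are toroidal by Lemma~\ref{lem:types}. These slopes are nonzero and have distance $4$, so the claim follows from (3) and (4).

At most two slopes in $\cA(K)$ give lens spaces, and the rest are toroidal. The claim therefore implies that $K$ has exactly two lens space surgeries and exactly three toroidal surgeries, and that all five are abelian. In particular \emph{every} toroidal surgery on $K$ is $\SL(2,\C)$-abelian, and Theorem~\ref{thm:chain} applies to $K$.

If $E_K\cong A_0$, then $K$ is $P(-2,3,7)$ up to mirroring. The $16$-surgery on this knot is toroidal (see \cite[\S1]{gw}), but it is not abelian by Proposition~\ref{prop:pretzel}. In the other cases, Theorem~\ref{thm:chain} provides a toroidal surgery $Y$ for which $\big|\,|H_1(Y)|-12k\,\big|$ equals $14$, or equals $|13n-5|$ with $n\neq0$. These numbers are greater than $4$, so $Y$ is not abelian by Lemma~\ref{lem:graph}. In each case we have a contradiction.
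\end{proof}

\begin{remark}
The classification in Theorem~\ref{thm:chain} is used only to lower the bound from five to four.
\end{remark}

\section{Satellite knots: the proof of Theorem~\ref{thm:main}}\label{sec:satellites}

We first study satellites of torus knots. In the next two lemmas, $K=P(C)$ has winding number $w\geq1$ and companion $C=T_{c,d}$. We let $h=\mu_C^{cd}\lambda_C$ and keep the notation $E_K=V\cup E_C$.

Since $h$ meets $\mu_C$ once, $V(h)$ is the exterior of a knot $K'\subset S^3$, namely the knot obtained from $P(U)$ by $-cd$ full twists of the solid torus. By \eqref{eq:homology}, we have $\mu_{K'}=\mu_K$ and $\lambda_{K'}=\mu_K^{cdw^2}\lambda_K$. Thus the slope $r=p/q$ for $K$, written in lowest terms with $q\geq1$, is the slope
\[ r'=r-cdw^2=\frac{p'}{q},\qquad p'=p-qcdw^2, \]
for $K'$. We write $\gamma=\mu_K^p\lambda_K^q$. If $q\geq2$ then $p'\neq0$, because $p'$ is coprime to $q$.

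\begin{lemma}\label{lem:divides}
If $r\in\cA(K)$ and $q\geq2$, then $p'$ divides $2w$. If moreover $qw$ is odd, then $p'$ divides $w$.
\end{lemma}

\begin{proof}
Let $\eta\in\C^*$ satisfy $\eta^{2w}\neq1$, and put $D=\diag(\eta,\eta^{-1})$. Lemma~\ref{lem:torus-reps} gives a nonabelian representation of $\pi_1(E_C)$ with
\[ \mu_C\mapsto D^w,\qquad \lambda_C\mapsto -D^{-cdw}. \]
By \eqref{eq:homology}, it extends over $V$ by an abelian representation with $\mu_K\mapsto D$. This extension sends $\gamma$ to $(-1)^{qw}D^{p'}$.

Since $r\in\cA(K)$, every solution of $\eta^{p'}=(-1)^{qw}$ must therefore satisfy $\eta^{2w}=1$. The lemma follows by taking $\eta=e^{2\pi i/p'}$ if $qw$ is even, and $\eta=e^{\pi i/p'}$ if $qw$ is odd.
\end{proof}

\begin{lemma}\label{lem:untwist}
If $r\in\cA(K)$, $q\geq2$, and $S^3_r(P(U))$ is a lens space, then $r'\in\cA(K')$.
\end{lemma}

\begin{proof}
If not, there is a nonabelian representation $\rho\colon\pi_1(V)\to\SL(2,\C)$ with $\rho(h)=\rho(\gamma)=1$.

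We first show that $\rho(\mu_C)\neq\pm1$. Otherwise $\rho(\lambda_C)=\pm1$ as well, so the induced representation in $\PSL(2,\C)$ factors through the cyclic group $\pi_1(S^3_r(P(U)))$. This would make $\rho$ abelian.

In the basis $\mu_K,\lambda_C$ of $H_1(V;\Z/2)$, we have
\[ h=(cdw,1),\qquad \gamma=(p,qw). \]
If these classes were equal, then $qw$ would be odd and $p'$ would be even, contradicting Lemma~\ref{lem:divides}. They are thus distinct, and $h$ is nonzero, so there is a character $\chi\colon\pi_1(V)\to\{\pm1\}$ with $\chi(h)=-1$ and $\chi(\gamma)=1$.

The nonabelian representation $\chi\rho$ sends $h$ to $-1$, sends $\gamma$ to $1$, and sends $\mu_C$ to a non-central element. It extends over $E_C$ by Lemma~\ref{lem:torus-reps}, and this contradicts $r\in\cA(K)$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
We prove by induction on the genus that $\cA(K)$ is sparse for every non-torus knot $K$. By Theorem~\ref{thm:hyperbolic}, we may assume that $K$ is a satellite, and we may also assume that $\cA(K)\neq\emptyset$.

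Let $N$ be the JSJ piece of $E_K$ which contains $\partial E_K$. Choose another boundary torus of $N$, and use it to write $K=P(C)$. By Proposition~\ref{prop:bs}, the winding number $w$ is positive and $P(U)$ is nontrivial. Schubert's inequality \cite[Proposition~2.10]{bz} says that
\[ g(K)\geq g(P(U))+w\,g(C). \]
So $P(U)$ and $C$ have smaller genus than $K$, and also $g(K)>w$. If either $P(U)$ or $C$ is not a torus knot, then $\cA(K)$ is sparse by induction and Proposition~\ref{prop:bs}.

We may thus assume that $P(U)=T_{a,b}$ and $C=T_{c,d}$. By Proposition~\ref{prop:bs} and \eqref{eq:torus}, the integers in $\cA(K)$ lie in $\{ab-1,ab,ab+1\}$. It therefore suffices to prove that $\cA(K)\setminus\Z$ is empty or consists of a single half-integer. Suppose that it is nonempty, and let $r=p/q$ be any element of it. Then $q\geq2$ and $p=qab\pm1$, and $S^3_r(P(U))$ is a lens space. There are three possibilities for $N$.

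\medskip\noindent
\underline{Case 1}: $N$ is a composing space.

Here $K=T_{a,b}\#T_{c,d}$. The Alexander polynomial of each summand has leading coefficients $1,-1$, so that of $K$ has leading coefficients $1,-2$. This contradicts Proposition~\ref{prop:bs}.

\medskip\noindent
\underline{Case 2}: $N$ is a cable space.

Here $w\geq2$ and $P(U)=T_{w,v}$ for some $v$ coprime to $w$. Then
\[ p'=qw(v-cdw)\pm1, \]
and $v-cdw\neq0$. So $p'$ is coprime to $w$ and $|p'|\geq3$. Hence $p'$ does not divide $2w$, which contradicts Lemma~\ref{lem:divides}.

\medskip\noindent
\underline{Case 3}: $N$ is hyperbolic.

The exteriors of $P(U)$ and $K'$ are obtained from $N(\lambda_C)$ and $N(h)$, respectively, by gluing nontrivial knot exteriors to any remaining JSJ tori. If $N(\lambda_C)$ were hyperbolic, then $P(U)$ would be a hyperbolic knot or a satellite, so $N(\lambda_C)$ is not hyperbolic. Since $\Delta(\lambda_C,h)=|cd|\geq6$, Theorem~\ref{thm:distance} says that $N(h)$ is hyperbolic. Thus $K'$ is a hyperbolic knot or a satellite, and in particular it is not a torus knot.

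Lemma~\ref{lem:untwist} gives $r'\in\cA(K')$. By Proposition~\ref{prop:lspace} and Lemma~\ref{lem:divides},
\[ 2g(K')-1\leq|r'|\leq\frac{2w}{q}\leq w, \]
so $g(K')\leq w<g(K)$. By induction, $\cA(K')$ is sparse. The knot $K'$ does not depend on $r$, so we have shown that
\[ \cA(K)\setminus\Z\ \subset\ \cA(K')+cdw^2. \]
The set on the right is sparse, and hence the set on the left consists of a single half-integer.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:pretzel}]
Proposition~\ref{prop:pretzel} provides four abelian slopes, and Theorem~\ref{thm:main} says that there are no more.
\end{proof}

\section{The A-polynomial: the proof of Theorem~\ref{thm:apoly}}\label{sec:apoly}

Let $\cE(K)\subset(\C^*)^2$ be the set of pairs $(M,L)$ for which some representation $\pi_1(E_K)\to\SL(2,\C)$ sends $\mu_K$ to $\diag(M,M^{-1})$ and $\lambda_K$ to $\diag(L,L^{-1})$. The Zariski closure of $\cE(K)$ is the union of the curve $\{A_K=0\}$ and a finite set \cite{ccgls}.

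Suppose that $J$ is a companion of $K$ with winding number $w\geq1$. Extending representations abelianly over the pattern exterior, by means of \eqref{eq:homology}, shows that
\begin{equation}\label{eq:transfer}
(\eta^w,L)\in\cE(J)\quad\Longrightarrow\quad(\eta,L^w)\in\cE(K).
\end{equation}
In this section we allow $K$ to be its own companion, with $w=1$. Cabling and connected sum have nonzero winding number, so every JSJ torus of a graph knot has nonzero winding number.

\begin{lemma}\label{lem:graph-extend}
Let $C$ be a nontrivial graph knot. There is a slope $h$ on $\partial E_C$, with $\Delta(h,\lambda_C)\geq6$, such that every homomorphism $\pi_1(\partial E_C)\to\PSL(2,\C)$ which kills $\lambda_C$ or $h$ extends over $E_C$.
\end{lemma}

\begin{proof}
A homomorphism killing $\lambda_C$ extends through $H_1(E_C)$. To define $h$, choose a torus knot companion $T=T_{c,d}$ of $C$ with winding number $u\geq1$, and let $h=\mu_C^{cdu^2}\lambda_C$.

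Suppose that $\mu_C\mapsto g$ and $h\mapsto1$. There is a representation $\pi_1(E_T)\to\PSL(2,\C)$ with
\[ \mu_T\mapsto g^u,\qquad \lambda_T\mapsto g^{-cdu}. \]
Indeed, we use Lemma~\ref{lem:torus-reps} if $g^u\neq1$, and the trivial representation otherwise. By \eqref{eq:homology}, it extends over $E_C$ with $\mu_C\mapsto g$ and $\lambda_C\mapsto g^{-cdu^2}$, as required.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:apoly}]
Let $A_K$ be a product of binomials, and suppose for a contradiction that $K$ is not a graph knot. Choose a hyperbolic JSJ piece $N$ as far as possible from $\partial E_K$ in the JSJ tree. Then there is a companion $J$ of $K$ with
\[ E_J=N\cup E_{C_1}\cup\dots\cup E_{C_k}, \]
where $k\geq0$ and the $C_i$ are nontrivial graph knots. Since $J$ is not a graph knot, our hypothesis says that its winding number $w$ is positive.

Let $h_i$ be the slope on $\partial E_{C_i}$ given by Lemma~\ref{lem:graph-extend}. We fill these tori of $N$ one at a time, along either $\lambda_{C_i}$ or $h_i$. By Theorem~\ref{thm:distance}, we can choose the slope at each step so that the result is still hyperbolic. We end with a hyperbolic manifold $N'$ whose boundary is $\partial E_J$. By Lemma~\ref{lem:graph-extend}, every $\PSL(2,\C)$ representation of $\pi_1(N')$ gives one of $\pi_1(E_J)$ with the same restriction to $\partial E_J$. The latter lifts to $\SL(2,\C)$ because $H^2(E_J;\Z/2)=0$.

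Thurston's deformations of the complete structure on $N'$ \cite{thurston,neumann-zagier} give representations, indexed by $z$ near $0\in\C$, for which $\mu_J$ and $\lambda_J$ have eigenvalues $\pm e^{z}$ and $\pm e^{v(z)}$. Here $v$ is holomorphic, $v(0)=0$, and the cusp shape $v'(0)$ is not real. By \eqref{eq:transfer}, for each small $z\neq0$ there is a point $(M,L)\in\cE(K)$ with
\[ M^{2w}=e^{2z},\qquad L^2=e^{2wv(z)}. \]
All but finitely many of these points lie on $\{A_K=0\}$, so uncountably many satisfy a single equation $M^aL^b=\zeta$ with $(a,b)\neq(0,0)$. Raising this equation to the power $2w$, we find that the holomorphic function
\[ \exp\big(2az+2bw^2v(z)\big) \]
takes one value uncountably often, and so it is constant. Its derivative at $0$ then gives $a+bw^2v'(0)=0$. This is impossible since $v'(0)\notin\R$, and the first claim follows.

For the second claim, let $K$ be a graph knot which is not a torus knot. We show that $A_K$ has factors of two different nonzero slopes. The knot $K$ has a companion $J$, of winding number $w\geq1$, which is either a cable of a nontrivial torus knot or a connected sum of at least two nontrivial torus knots.

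Say that an integer $s$ \emph{occurs} for $J$ if $\cE(J)$ contains infinitely many points with $M^sL=\pm1$. In that case \eqref{eq:transfer} shows that $A_K$ has a factor of slope $sw^2$. So it suffices to find two distinct nonzero integers that occur for $J$.

Suppose that $J$ is the $(u,v)$-cable of $T_{c,d}$, with winding number $u\geq2$. Then $cdu^2$ occurs by Lemma~\ref{lem:torus-reps} and \eqref{eq:transfer}. The cabling slope $uv$ occurs by the cabling formula of Ni and Zhang \cite[\S2]{ni-zhang}. These integers are nonzero, and they are distinct because $u$ does not divide $v$.

Suppose instead that $J=T_{c_1,d_1}\#T_{c_2,d_2}\#\cdots$. Representations of the summands that agree on the meridian combine to give a representation of $\pi_1(E_J)$, and the images of the longitudes multiply. We use the representations of Lemma~\ref{lem:torus-reps} on one or both of the first two summands, and abelian ones on all other summands. This shows that $c_1d_1$, $c_2d_2$ and $c_1d_1+c_2d_2$ all occur. Among these three integers there are always two which are distinct and nonzero.
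\end{proof}

\end{document}
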